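\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\B}{\mathcal B}
\newcommand{\RR}{\mathcal R}
\newcommand{\M}{\mathfrak M}
\newcommand{\Sing}{\mathfrak S}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\x}{\mathbf x}
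\newcommand{\y}{\mathbf y}
\newcommand{\vv}{\mathbf v}
\newcommand{\ee}{\mathbf e}
\newcommand{\HH}{\mathbf H}
\newcommand{\al}{\boldsymbol\alpha}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{\bfseries Bateman--Horn conjecture for tuples of polynomials of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-2em}
\begin{abstract}
In 1962, Bateman and Horn predicted how often several polynomials are simultaneously prime. In 2012, Green, Tao and Ziegler completed the proof of the multivariate form of this prediction for linear polynomials whose leading forms are pairwise non-proportional. We prove it in all degrees, with the same condition on the leading forms, when each nonlinear polynomial has sufficiently large Birch rank. No condition is placed on the joint singular locus or on the ranks of linear combinations. In particular, the conjecture holds for every tuple of pairwise non-proportional nonsingular forms in sufficiently many variables. As an application we obtain the Hasse principle for systems of cyclic norm equations.
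\end{abstract}

\section{Introduction}

For $t\in\Z$, put $\vartheta(t)=\log|t|$ if $|t|$ is prime and $\vartheta(t)=0$ otherwise. A \emph{box} $\RR\subset\R^n$ is a fixed product of compact intervals of positive length. Sums over $N\RR$ run over its integer points, and $N\ge3$ is an integer. In 1962, Bateman and Horn \cite{BH} proposed an asymptotic formula for the simultaneous prime values of polynomials in one variable. Its multivariate form (see \cite[Conjecture A.3]{DS} and \cite[Conjecture 1.1]{AW}) predicts that
\begin{equation}\label{eq:BH}
 \lim_{N\to\infty}\frac1{N^n}\sum_{\x\in N\RR}\prod_{i=1}^R\vartheta(P_i(\x))=\Sing\vol(\RR)
\end{equation}
for irreducible, pairwise non-proportional $P_1,\dots,P_R\in\Z[x_1,\dots,x_n]$, where
\begin{equation}\label{eq:series}
 \Sing=\prod_p\beta_p,\qquad
 \beta_p=\Bigl(1-\frac1p\Bigr)^{-R}
 \frac{\#\{\x\in\F_p^n:P_1(\x)\cdots P_R(\x)\ne0\}}{p^n}.
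\end{equation}

For linear polynomials with pairwise non-proportional leading forms, \eqref{eq:BH} is the theorem of Green, Tao and Ziegler \cite{GT,GTM,GTZ}. Leng \cite{Leng} improved its error term to an arbitrary power of the logarithm. For a single nonlinear polynomial, there are the theorems of Friedlander and Iwaniec \cite{FI} on $x^2+y^4$ and of Heath-Brown \cite{HB} on $x^3+2y^3$. Destagnol and Sofos \cite{DS} treated one polynomial of degree $d$ and Birch rank at least $\max\{4,(d-1)2^{d-1}+1\}$.

Less is known for nonlinear tuples. Green and Sawhney \cite{GS} treated the triples $(x,y,x^2+my^2)$, and Achenjang and Woo \cite{AW} studied linear forms together with one quadratic form. Tao and Ziegler \cite{TZ} counted prime patterns $y+g_1(\x),\dots,y+g_R(\x)$ in which $y$ is an additional, long variable; see \cite{MTW} for a quantitative version. Heath-Brown and Pierce \cite{HBP} found simultaneous prime values of a nonsingular pair of quadratic forms in five variables. In general degree, the circle method \cite{Birch,Schmidt,BHB,DLS} requires the \emph{system} to have large rank, so that in each degree every nontrivial linear combination of the leading forms has large rank. This can fail for nonsingular forms in any number of variables, as the tuple $F,F+x_1^d,F+2x_1^d$ shows. We will prove that large rank of the individual polynomials is enough.

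\subsection{Main results for tuples of polynomials}

The \emph{leading form} of a polynomial $P$ is its homogeneous part $F$ of highest degree. If $\deg P\ge2$, the \emph{Birch rank} of $P$ is
\[
 \B(P)=n-\dim\{\x\in\C^n:\nabla F(\x)=0\}.
\]
Thus $\B(P)=n$ when $F$ is nonsingular. If $\deg P=1$, we put $\B(P)=\infty$.

\begin{theorem}\label{thm:main}
For all $d,D\ge1$ there is a constant $K(d,D)$ with the following property. Let $P_1,\dots,P_R\in\Z[x_1,\dots,x_n]$ be nonconstant polynomials of degree at most $d$ which span a $\Q$-vector space of dimension at most $D$. Suppose that their leading forms are pairwise non-proportional and that
\begin{equation}\label{eq:rank}
 \B(P_i)\ge K(d,D)\qquad(1\le i\le R).
\end{equation}
Then for every box $\RR$ and every $A>0$,
\begin{equation}\label{eq:main}
 \sum_{\x\in N\RR}\prod_{i=1}^R\vartheta(P_i(\x))
 =\Sing\vol(\RR)N^n+O\bigl(N^n(\log N)^{-A}\bigr).
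\end{equation}
The product $\Sing$ converges absolutely. It is positive if and only if $P_1\cdots P_R$ has no fixed prime divisor.
\end{theorem}

For $d=1$ this is the known linear theorem. Removing the condition on the leading forms would prove the twin prime conjecture, since one could take the pair $P,P+2$. The constant $K(d,D)$ comes from an iteration and is computable but very large. The implied constant in \eqref{eq:main} depends on the $P_i$, $\RR$ and $A$, and is ineffective because we use Siegel's theorem.

One may always take $D=R$. If the leading forms are positive on $\RR$, then $\log P_i(\x)=(\deg P_i)\log N+O(1)$ on $N\RR$ for large $N$. This gives the following consequence.

\begin{corollary}\label{cor:smooth}
Let $F_1,\dots,F_R$ be any pairwise non-proportional nonsingular integer forms, of degrees $d_i\le d$, in $n\ge K(d,R)$ variables. Suppose that they are positive on $\RR$ and that their product has no fixed prime divisor. Then
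\[
 \#\{\x\in N\RR\cap\Z^n:F_1(\x),\dots,F_R(\x)\text{ are prime}\}
 \sim\frac{\Sing\vol(\RR)}{d_1\cdots d_R}\,\frac{N^n}{(\log N)^R}.
\]
\end{corollary}

The bound \eqref{eq:rank} does not involve $R$. Hence a fixed number of variables can accommodate arbitrarily long tuples, as in the next statement on constellations. Put $[N]=\{1,\dots,N\}$.

\begin{corollary}\label{cor:const}
Let $F$ be a nonsingular integer form of degree $d\ge2$ in $n\ge K\bigl(d,\binom{d+r}{r}\bigr)$ variables, with no fixed prime divisor. For any number of distinct vectors $\vv_1,\dots,\vv_R\in\Z^n$ lying in a subspace of dimension $r$, there is $\Sing>0$ such that
\[
 \sum_{\x\in[N]^n}\sum_{t\in[N]}\prod_{i=1}^R\vartheta\bigl(F(\x+t\vv_i)\bigr)\sim\Sing N^{n+1}.
\]
\end{corollary}

Indeed, the forms $F(\x+t\vv_i)$ in $(\x,t)$ have Birch rank $n$. By Taylor's formula their span has dimension at most $\binom{d+r}{r}$. If two of them were proportional, they would be equal, and then $\nabla F(\vv_i-\vv_j)=\nabla F(0)=0$, which is impossible. Taking $t=0$ shows that their product has no fixed prime divisor. Note that the difference of any two of these forms is divisible by $t$, so it has Birch rank at most $2$.

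\subsection{Bounded functions and norm equations}

Theorem~\ref{thm:main} rests on an estimate for arbitrary bounded functions. Put $e(t)=\exp(2\pi it)$ and $\Delta_hf(t)=f(t)\overline{f(t+h)}$. For a finitely supported $f:\Z\to\C$ and $s\ge2$, the Gowers norm and its normalization at scale $X$ are defined by
\[
 \norm f_{U^s}^{2^s}=\sum_{t,h_1,\dots,h_s\in\Z}\Delta_{h_1}\cdots\Delta_{h_s}f(t),
 \qquad \norm f_{U^s(X)}=X^{-(s+1)/2^s}\norm f_{U^s}.
\]

\begin{theorem}\label{thm:gowers}
Let $P_1,\dots,P_R\in\Z[x_1,\dots,x_n]$ be nonconstant polynomials of degree at most $d$ which span a space of dimension at most $D$. Suppose that $\deg P_1=d$, that $\B(P_1)\ge K(d,D)$, and that the leading form of $P_1$ is not proportional to that of any other $P_i$. Fix a box $\RR$ and $C\ge1$. Then there are $s\ge2$ and $c>0$ such that
\begin{equation}\label{eq:gowers}
 \frac1{N^n}\Bigl|\sum_{\x\in N\RR}e(\bxi\cdot\x)\prod_{i=1}^Rf_i(P_i(\x))\Bigr|
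 \ll(\log N)^{2n}\bigl(\norm{f_1}_{U^s(N^d)}+N^{-1}\bigr)^c,
\end{equation}
uniformly for $\bxi\in\R^n$ and for functions $f_i:\Z\to\C$ supported on $[-CN^d,CN^d]$ with $|f_i|\le1$.
\end{theorem}

Here the ranks of $P_2,\dots,P_R$ are arbitrary.

Colliot-Th\'el\`ene and Sansuc \cite{CTS} showed how simultaneous prime values lead to rational points. Their argument, with Theorem~\ref{thm:main} in place of Schinzel's hypothesis, gives an unconditional result.

\begin{theorem}\label{thm:hasse}
Let $F_1,\dots,F_R$ be forms satisfying the hypotheses of Theorem~\ref{thm:main}, and let $k_1,\dots,k_R$ be cyclic extensions of $\Q$. If the system
\begin{equation}\label{eq:norm}
 F_i(\x)=\operatorname{Norm}_{k_i/\Q}(z_i)\ne0\qquad(1\le i\le R)
\end{equation}
is soluble over every completion of $\Q$, then it is soluble over $\Q$.
\end{theorem}

\subsection{Main ideas in the proofs}

Following Schmidt \cite{Schmidt} and Cook and Magyar \cite{CM}, we express all the $P_i$ through a bounded family of forms to which the circle method applies. If $\HH_d$ denotes the members of degree $d$ and $\HH'$ the others, then
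\[
 P_i=\ell_i(\HH_d)+\Phi_i(\HH')
\]
with $\ell_i$ linear. The rank of $P_1$ is used only to show that $\ell_1\ne0$.

We make a dissection in the frequencies of $\HH_d$ alone. The minor arcs are handled by Parseval's formula and a mean square estimate. For a single polynomial, this is the argument of Destagnol and Sofos \cite{DS} and of Wang and Yang \cite[Proposition 2.5]{WY}. In our setting the $\ell_i$ may be dependent, or even equal, so distribution in residue classes does not determine the major arcs. We therefore do not evaluate them. We use them to insert a new variable $u$ of size $N^d$, which moves $P_i$ to $P_i+a_iu$ with fixed integers $a_i$.

Next we shift $\x$ along a line $\x+z\vv$. For each $\x$ this produces a polynomial progression
\[
 u+\frac{P_i(\x+z\vv)-P_i(\x)}{a_i}
\]
in $(u,z)$. Its leading coefficients are bounded, but the others can be as large as $N^{d-1}$. We regard it as the image of one fixed progression in a lattice of higher dimension. Such lifts are a familiar source of uniformity for discrete Radon transforms; see \cite{IW}. The lifted progression is controlled by a theorem of Kravitz, Kuca and Leng \cite{KKL}, which extends work of Peluse \cite{Peluse}. The arithmetic input is Leng's estimate \cite{Leng} for the Gowers norms of the primes, which depends on the inverse theorem of Leng, Sah and Sawhney \cite{LSS}.

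Section~\ref{sec:circle} inserts the variable $u$. The three theorems are then proved in Sections~\ref{sec:gowers}--\ref{sec:hasse}. Appendix~\ref{app} puts Leng's estimate in the form that we need.

\section{Circle method}\label{sec:circle}

Let $\T=\R/\Z$, let $\norm t$ be the distance from $t$ to $\Z$, and let $|\x|$ be the maximum norm. Put $L=(\log N)^n$. Implied constants may depend on all fixed polynomials, boxes and weights, and $N$ is assumed to be large.

The norm $U^s$ is invariant under translation, reflection and multiplication by linear phases. We also use four standard facts:
\begin{align}
 \norm{f(a\,\cdot+b)}_{U^s}&\le\norm f_{U^s}
 &&(a,b\in\Z,\ a\ne0),\label{eq:G1}\\
 \sum_h\norm{\Delta_hf}_{U^s}^{2^s}&=\norm f_{U^{s+1}}^{2^{s+1}},\label{eq:G2}\\
 \norm f_{U^s(X)}^{2^s}&\ll X^{-1}\sum_t|f(t)|^{2^s}
 &&(f\text{ supported on }J),\label{eq:G3}\\
 \Bigl|\sum_{u\in J}f(u)e(\beta u)\Bigr|&\ll X\norm f_{U^2(X)}
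 &&(\beta\in\R).\label{eq:G4}
\end{align}
Here $J$ is any interval of length $O(X)$. For \eqref{eq:G1}, expand the indicator of a residue class into linear phases. Identity \eqref{eq:G2} follows from the definition, and \eqref{eq:G3} from H\"older's inequality. The left side of \eqref{eq:G4} is at most $\norm{\widehat f\,}_4\norm{\widehat{1_J}}_{4/3}\ll X^{1/4}\norm f_{U^2}$.

A \emph{family} is a tuple $\HH=(\HH_1,\dots,\HH_d)$, where $\HH_k=(H_{k,1},\dots,H_{k,r_k})$ consists of $r_k\ge0$ integer forms of degree $k$. Its \emph{size} is $m=r_1+\dots+r_d$. Let $\Gamma_{k,l}$ be the symmetric multilinear form with $\Gamma_{k,l}(\x,\dots,\x)=k!\,H_{k,l}(\x)$. It has integer coefficients. Let $\ee_1,\dots,\ee_n$ be the standard basis of $\Z^n$.

\begin{definition}\label{def:regular}
A family is \emph{$T$-regular} if the forms in $\HH_1$ are linearly independent and the following holds for every $k\ge2$. For $Z\ge1$, the number of integer tuples $(\x_1,\dots,\x_{k-1})$ with $|\x_i|\le Z$ for which the matrix
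\begin{equation}\label{eq:matrix}
 \bigl(\Gamma_{k,l}(\x_1,\dots,\x_{k-1},\ee_j)\bigr)_{l\le r_k,\ j\le n}
\end{equation}
has rank less than $r_k$ is $O(Z^{(k-1)n-T})$.
\end{definition}

For a rational form $F$ of degree at least $2$, let $h(F)$ be the least $h\ge0$ such that $F=U_1V_1+\dots+U_hV_h$ with rational forms $U_i,V_i$ of positive degree. Schmidt \cite[Proposition III and its Corollary]{Schmidt} proved that the estimate in Definition~\ref{def:regular} holds in degree $k$ if every nontrivial rational linear combination $F$ of $\HH_k$ satisfies $h(F)\ge h_0(k,r_k,T)$. The function $h_0$ does not depend on $n$. The next lemma is the usual regularization; compare \cite[Proposition 1]{CM}.

\begin{lemma}\label{lem:regular}
Let $d,D\ge1$ and $T:\N\to\N$. There is $m_0=m_0(d,D,T)$ such that any $D$ nonzero rational forms with degrees in $[d]$ are polynomials over $\Q$ in the members of a $T(m)$-regular family of some size $m\le m_0$.
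\end{lemma}

\begin{proof}
Start with the given forms, and let $m$ denote the current size. If the linear members are dependent, delete a redundant one. If a nontrivial combination $F$ of the members of degree $k\ge2$ has $h(F)<h_0(k,r_k,T(m))$, delete one member occurring in $F$ and insert the corresponding forms $U_i,V_i$. Neither operation makes the algebra generated by the family smaller.

Each operation decreases $(r_d,\dots,r_1)$ lexicographically, and each such vector has only finitely many possible successors. By K\"onig's lemma, the process stops at a size bounded in terms of $d,D,T$. After clearing denominators, Schmidt's theorem shows that the final family is $T(m)$-regular.
\end{proof}

Weyl differencing and Davenport's shrinking lemma give the following estimate; see \cite[Lemmas 2.1--2.4]{Birch}.

\begin{lemma}\label{lem:weyl}
Let $\phi\in\R[y_1,\dots,y_n]$ have degree at most $k$, where $k\ge2$. Let $\Gamma$ be the multilinear form attached as above to its part of degree $k$. Suppose that $2\le Z\le Y$ and $|\sum_{\y\in[Y]^n}e(\phi(\y))|\ge\delta Y^n$. Then
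\[
 \norm{\Gamma(\x_1,\dots,\x_{k-1},\ee_j)}\le Z^{k-1}Y^{-k}\qquad(1\le j\le n)
\]
holds for $\gg_{n,k}\delta^{2^{k-1}}(\log Y)^{-n}Z^{(k-1)n}$ integer tuples with $|\x_i|\le Z$.
\end{lemma}

Fix $w\in C_c^\infty(\R^n)$. For a family $\HH$ of size $m$, for $\bxi\in\R^n$ and for $\al=(\al_1,\dots,\al_d)\in\T^m$, define
\[
 S(\al)=N^{-n}\sum_{\x\in\Z^n}w(\x/N)\,e\bigl(\al\cdot\HH(\x)+\bxi\cdot\x\bigr).
\]
As in \cite{Schmidt,BHB}, we approximate the frequencies one degree at a time, starting from the top.

\begin{lemma}\label{lem:large}
There is $T=T(d,m)$ such that the following holds for every $T$-regular family of size $m$. Let $0<\delta\le1$, put $V=(L/\delta)^{1/(m+1)}$, and suppose that $|S(\al)|\ge\delta$. Then there is an integer $1\le q\le V$ with
\[
 \norm{q\alpha_{k,l}}\le VN^{-k}\quad(k\ge2,\ l\le r_k),\qquad
 \norm{q\lambda_j}\le VN^{-1}\quad(j\le n),
\]
where $\lambda_j=\al_1\cdot\HH_1(\ee_j)+\xi_j$.
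\end{lemma}

\begin{proof}
We may assume that $V<N^d$, since otherwise $q=1$ works. Let $\eta>0$ be small in terms of $d$ and $m$, and put
\[
 Z=(L/\delta)^\eta,\qquad T=\lceil2^d/\eta\rceil.
\]
Then $Z\ge L^\eta$ tends to infinity with $N$. All exponents $A\ge1$ below are bounded in terms of $d$ and $m$ only. We may therefore choose $\eta$ so that $Z^{4A}\le\min(V,N)$ for each of them.

We show by downward induction on $k=d,\dots,1$ that, for some such $A$, there is $q$ with
\begin{equation}\label{eq:induction}
 1\le q\le Z^A,\qquad \norm{q\alpha_{j,l}}\le Z^AN^{-j}\quad(j>k,\ l\le r_j).
\end{equation}
For $k=d$ take $q=1$. Assume \eqref{eq:induction}. For $j>k$ write $\al_j=\mathbf a_j/q+\boldsymbol\beta_j$, with $\mathbf a_j$ integral and $|\boldsymbol\beta_j|\le Z^AN^{-j}$. The function
\[
 W(\x)=w(\x/N)\,e\Bigl(\sum_{j>k}\boldsymbol\beta_j\cdot\HH_j(\x)\Bigr)
\]
is supported where $|\x|\ll N$. Its derivatives of order $i$ are $O_i((Z^A/N)^i)$.

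Suppose that $k\ge2$ and $r_k\ge1$; if $r_k=0$ the inductive step is empty. Put $Y=\lfloor N/Z^{2A}\rfloor\ge Z$. Replace $\x$ by $\x+q\y$ in $S(\al)$ and average over $\y\in[Y]^n$. The factors $e(\mathbf a_j\cdot\HH_j(\x+q\y)/q)$ do not depend on $\y$. Hence for some $\x_0$ and some real polynomial $\phi$ of degree less than $k$,
\[
 \Bigl|\sum_{\y\in[Y]^n}W(\x_0+q\y)\,e\bigl(q^k\al_k\cdot\HH_k(\y)+\phi(\y)\bigr)\Bigr|\gg\delta Y^n.
\]
Since $qY\le N/Z^A$, the function $\mathbf t\mapsto W(\x_0+qY\mathbf t)$ has bounded derivatives of every order. On $[0,1]^n$ it is thus a superposition of linear phases of total mass $O(1)$. We may remove it from the last inequality by changing the linear part of $\phi$.

Lemma~\ref{lem:weyl} now gives
\[
 \gg\delta^{2^{k-1}}L^{-1}Z^{(k-1)n}\ge L\,Z^{(k-1)n-T}
\]
tuples with $|\x_i|\le Z$ and
\[
 \Bigl\|q^k\sum_l\alpha_{k,l}\Gamma_{k,l}(\x_1,\dots,\x_{k-1},\ee_j)\Bigr\|\le Z^{k-1}Y^{-k}\qquad(1\le j\le n).
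\]
By regularity, the matrix \eqref{eq:matrix} has rank $r_k$ for one of them. Let $q'\ll Z^{(k-1)r_k}$ be the absolute value of a nonzero minor of order $r_k$. Cramer's rule gives
\[
 \norm{q'q^k\alpha_{k,l}}\ll Z^{(k-1)r_k}Y^{-k}\qquad(l\le r_k).
\]
Thus \eqref{eq:induction} holds for $k-1$, with $q'q^k$ in place of $q$ and a larger $A$.

Finally take $k=1$. Then $N^nS(\al)=\sum_\x W(\x)\chi(\x)e(\boldsymbol\lambda\cdot\x)$, where $|\chi|=1$ and $\chi$ has period $q$ in each variable. Summing by parts $i$ times with step $q\ee_j$ gives
\[
 \delta\,\norm{q\lambda_j}^i\ll_i(Z^{2A}/N)^i.
\]
For $i=\lceil1/\eta\rceil$ we have $\delta^{-1/i}\le Z$. Hence $\norm{q\lambda_j}\ll Z^{2A+1}/N$, and the lemma follows.
\end{proof}

Let $d\ge2$ and let $\HH$ be as in Lemma~\ref{lem:large}. Put $r=r_d$ and $\mathcal D=\sum_kkr_k$. With $V$ as in that lemma, define the major arcs by
\[
 \M(\delta)=\bigcup_{1\le q\le V}\{\al_d\in\T^{r}:\norm{q\alpha_{d,l}}\le VN^{-d}\text{ for all }l\le r\}.
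\]
The frequencies of lower degree are not restricted.

\begin{corollary}\label{cor:arcs}
Uniformly for $0<\delta\le1$ and $\bxi\in\R^n$,
\[
 |\M(\delta)|\ll L\delta^{-1}N^{-dr},\qquad
 \int_{\al_d\notin\M(\delta)}|S(\al)|^2\dd\al\ll L\delta N^{-\mathcal D}.
\]
\end{corollary}

\begin{proof}
The first bound follows from $V^{r+1}\le L/\delta$. Since $\HH_1$ is linearly independent, there are $r_1$ indices $j$ for which the map $\al_1\mapsto(\lambda_j)$ preserves Haar measure on $\T^{r_1}$. Applying Lemma~\ref{lem:large} with $t$ in place of $\delta$ and summing over $q$, we get
\[
 |\{\al\in\T^m:|S(\al)|\ge t\}|\ll Lt^{-1}N^{-\mathcal D}\qquad(0<t\le1).
\]
If $\al_d\notin\M(\delta)$, then $|S(\al)|<\delta$. Multiply the last bound by $2t$ and integrate over $0<t<\delta$.
\end{proof}

We now fix the constant in the theorems. Let $K(d,D)\ge3$ be an integer larger than $m_0(d',D',T(d',\cdot))$ for all $d'\le d$ and $D'\le dD$, chosen to be nondecreasing in $d$.

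\begin{proposition}\label{prop:transfer}
Under the hypotheses of Theorem~\ref{thm:gowers}, there are a set $I\subseteq[R]$ containing $1$, nonzero integers $a_i$ $(i\in I)$ and a constant $C_1$, all independent of $N$, $\bxi$ and the $f_i$, with the following property. Put
\[
 g_{\x,\mathbf c}(u)=\prod_{i\in I}f_i\bigl(P_i(\x)+c_i+a_iu\bigr),\qquad
 U=\max_{\substack{\mathbf c\in\Z^I\\|\mathbf c|\le C_1N^d}}
 \frac1{N^n}\sum_{|\x|\le C_1N}\norm{g_{\x,\mathbf c}}_{U^2(N^d)}.
\]
Then for $0<\delta\le1$, the left side of \eqref{eq:gowers} is $O\bigl(L^2(\delta^{1/2}+\delta^{-1}U)\bigr)$.
\end{proposition}

\begin{proof}
\noindent\textit{The case $d=1$.}
Take $I=[R]$ and choose $\mathbf b\in\Z^n$ so that all $a_i=P_i(\mathbf b)-P_i(0)$ are nonzero. Replace $\x$ by $\x+u\mathbf b$ and average over $u\in[N]$. For each $\x$, the condition $\x+u\mathbf b\in N\RR$ restricts $u$ to an interval, which is empty unless $|\x|\ll N$. By \eqref{eq:G4}, the left side of \eqref{eq:gowers} is $O(U)$.

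\medskip
\noindent\textit{The case $d\ge2$.}
Apply Lemma~\ref{lem:regular} to the nonconstant homogeneous parts of a basis for the span of the $P_i$. We obtain a $T(d,m)$-regular family $\HH=(\HH',\HH_d)$ of size $m<K(d,D)$. Give $H_{k,l}$ the weight $k$. The part of $P_i$ of degree $j\le d$ can be written as a weighted homogeneous polynomial of weight $j$ in $\HH$. Therefore
\begin{equation}\label{eq:decomp}
 P_i=\ell_i(\HH_d)+\Phi_i(\HH'),
\end{equation}
with rational linear forms $\ell_i$ and rational polynomials $\Phi_i$.

Suppose that $\ell_1=0$. Then the leading form of $P_1$ is a polynomial in $\HH'$ without constant or linear terms. Its gradient vanishes on the cone $\HH'=0$, which has codimension at most $m$. This contradicts $\B(P_1)\ge K(d,D)$. Hence $I=\{i:\ell_i\ne0\}$ contains $1$. Choose $\mathbf b\in\Z^r$ so that $a_i=\ell_i(\mathbf b)$ is a nonzero integer for every $i\in I$.

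Fix $w\in C_c^\infty(\R^n)$ equal to $1$ on $\RR$. The Fourier transform of the indicator of $N\RR\cap\Z^n$ has $L^1$ norm $O(L)$ on $\T^n$. Thus it suffices to prove, uniformly in $\bxi$, that
\begin{equation}\label{eq:smooth}
 \Sigma:=N^{-n}\sum_\x w(\x/N)e(\bxi\cdot\x)\prod_{i=1}^Rf_i(P_i(\x))
 \ll L(\delta^{1/2}+\delta^{-1}U).
\end{equation}
Extend each $f_i$ by zero to $\Q$. Choose $C_2$ so that $|\HH_k(\x)|\le C_2N^k$ for all $k$ whenever $w(\x/N)\ne0$. For $\mathbf h=(\mathbf h',\mathbf h_d)\in\Z^m$ put
\[
 \Theta(\mathbf h)=\prod_{i=1}^Rf_i\bigl(\ell_i(\mathbf h_d)+\Phi_i(\mathbf h')\bigr)
\]
if $|\mathbf h_k|\le C_2N^k$ for all $k$, and put $\Theta(\mathbf h)=0$ otherwise. Let $\widehat\Theta(\al)=\sum_{\mathbf h}\Theta(\mathbf h)e(-\al\cdot\mathbf h)$. By \eqref{eq:decomp}, orthogonality and Parseval's formula,
\[
 \Sigma=\int_{\T^m}S(\al)\widehat\Theta(\al)\dd\al,\qquad
 \int_{\T^m}|\widehat\Theta(\al)|^2\dd\al\ll N^{\mathcal D}.
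\]
By Cauchy--Schwarz and Corollary~\ref{cor:arcs}, the region $\al_d\notin\M(\delta)$ contributes $O((L\delta)^{1/2})$.

Now fix $\al_d\in\M(\delta)$. Integration over the remaining frequencies imposes $\mathbf h'=\HH'(\x)$. Writing $\mathbf h_d=\HH_d(\x)+\y$, we find that this integral equals
\begin{equation}\label{eq:inner}
 N^{-n}\sum_\x w(\x/N)e(\bxi\cdot\x)
 \sum_{\substack{\y\in\Z^r\\|\HH_d(\x)+\y|\le C_2N^d}}
 e(-\al_d\cdot\y)\prod_{i=1}^Rf_i\bigl(P_i(\x)+\ell_i(\y)\bigr).
\end{equation}
All $\y$ occurring here lie in the cube $|\y|\le2C_2N^d$. Its integer points are covered by $O(N^{d(r-1)})$ disjoint progressions $\{\y_0+u\mathbf b:u\in\Z\}$ with $\y_0$ in the cube. On each progression, the condition on $\y$ restricts $u$ to an interval of length $O(N^d)$. The factors with $i\notin I$ do not depend on $u$. Put $c_i=\ell_i(\y_0)$. The sum over $u$ vanishes unless every $c_i$ is an integer, and in that case \eqref{eq:G4} bounds it by $O(N^d\norm{g_{\x,\mathbf c}}_{U^2(N^d)})$.

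Summing over $\x$ and then over $\y_0$, we see that \eqref{eq:inner} is $O(N^{dr}U)$. By Corollary~\ref{cor:arcs}, the major arcs contribute $O(L\delta^{-1}U)$. This proves \eqref{eq:smooth}.
\end{proof}

\section{Proof of Theorem~\ref{thm:gowers}}\label{sec:gowers}

Throughout this section $X=N^d$. The following is a special case of \cite[Theorem 1.2]{KKL}, with the box norm written out. We denote the first standard basis vector of $\Z^E$ by $\ee_0$.

\begin{proposition}\label{input:KKL}
Fix $C\ge1$ and distinct polynomials $\mathbf p_1,\dots,\mathbf p_t\in\Z^E[z]$ of degree $d$ without constant terms. Suppose that their leading coefficients are $b_i\ee_0$, with $b_i\ne b_1$ for $i\ge2$. There are $A,\sigma\ge1$ and nonzero integers $m_1,\dots,m_\sigma$ with the following property. Let $G_0,\dots,G_t:\Z^E\to\C$ be supported on $[-CX,CX]^E$, with $|G_i|\le1$. If $0<\delta\le1$ and
\[
 \Bigl|\frac1N\sum_{z\in[N]}\sum_{\y\in\Z^E}G_0(\y)\prod_{i=1}^tG_i(\y+\mathbf p_i(z))\Bigr|\ge\delta X^E,
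\]
then either $N\ll\delta^{-A}$ or
\begin{equation}\label{eq:box}
 \sum_{\mathbf k\in\Z^\sigma}\nu(\mathbf k)\sum_{\y\in\Z^E}
 \Delta_{k_1\ee_0}\cdots\Delta_{k_\sigma\ee_0}G_1(\y)\gg\delta^AX^E.
\end{equation}
Here $\nu$ is the distribution of $(m_j(h_j-h_j'))_{j\le\sigma}$, where the $h_j,h_j'$ are independent and uniform on an interval of $\asymp X$ integers.
\end{proposition}

We deduce an estimate on $\Z$ which is uniform in the lower coefficients.

\begin{lemma}\label{lem:uniform}
Fix $C\ge1$ and integers $b_1,\dots,b_t$ with $b_i\ne b_1$ for $i\ge2$. There are $s\ge2$ and $0<c\le1$ with the following property. Let
\[
 p_i(z)=b_iz^d+\sum_{k=1}^{d-1}b_{ik}z^k\in\Z[z]
\]
satisfy $|p_i(z)|\le CX$ for $z\in[N]$. Let $g_i:\Z\to\C$ be supported on $[-CX,CX]$, with $|g_i|\le1$. Then, uniformly in the $b_{ik}$,
\begin{equation}\label{eq:uniform}
 \frac1{NX}\Bigl|\sum_{z\in[N]}\sum_{u\in\Z}\prod_{i=1}^tg_i(u+p_i(z))\Bigr|
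 \ll\bigl(\norm{g_1}_{U^s(X)}+N^{-1}\bigr)^c.
\end{equation}
\end{lemma}

\begin{proof}
Replacing $u$ by $u+bz^d$ for a fixed integer $b$ and enlarging $C$, we may assume that all $b_i\ne0$ and that $C$ is an integer. If two of $p_2,\dots,p_t$ coincide, we multiply the corresponding functions. Thus the $p_i$ may be taken distinct. Let $\delta\ll1$ be the left side of \eqref{eq:uniform}, and assume that $\delta>0$.

Put $M=5CX$ and $\widetilde g_i(u)=\sum_{j\in\Z}g_i(u+jM)$. Only $-M/2<u\le M/2$ contributes to \eqref{eq:uniform}. For these $u$ we have $g_i(u+p_i(z))=\widetilde g_i(u+p_i(z))$. We may therefore replace $g_i$ by $\widetilde g_i$ and sum over $u\bmod M$.

Let $E=1+t(d-1)$, and label the basis of $\Z^E$ by $\ee_0$ and $\ee_{ik}$ for $i\le t$, $1\le k<d$. Put
\[
 \mathbf p_i(z)=b_iz^d\ee_0+\sum_{k=1}^{d-1}z^k\ee_{ik}.
\]
These polynomials are distinct and do not depend on the $b_{ik}$. Define a homomorphism $\pi:\Z^E\to\Z/M\Z$ by $\pi(\ee_0)=1$ and $\pi(\ee_{ik})=b_{ik}$. Then $\pi(\mathbf p_i(z))=p_i(z)$.

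Write $\y=(y_0,\y')$, and let $\rho(\y')\in[0,M)$ represent $\pi(0,\y')$. Let $G_0$ be the indicator of $[M]^E$. For a large fixed integer $J$ and $i\ge1$, set
\[
 G_i(\y)=1_{|\y'|\le JM}\sum_{|j|\le J}g_i\bigl(y_0+\rho(\y')+jM\bigr).
\]
The summands have disjoint supports, so $|G_i|\le1$. Each $G_i$ is supported where $|\y|\ll X$. Moreover,
\[
 G_i(\y+\mathbf p_i(z))=\widetilde g_i\bigl(\pi(\y)+p_i(z)\bigr)
 \qquad(\y\in[M]^E,\ z\in[N]).
\]
The map $\pi$ takes each value exactly $M^{E-1}$ times on $[M]^E$. Hence the average in Proposition~\ref{input:KKL} has absolute value $\delta XM^{E-1}\ge\delta X^E$. Apply that proposition with $\min(\delta,1)$. If $N\ll\delta^{-A}$, we are done. Otherwise \eqref{eq:box} holds.

For fixed $\y'$, the function $G(u)=G_1(u,\y')$ is a sum of at most $2J+1$ translates of $g_1$. Since $\sum_{\mathbf k}\nu(\mathbf k)^2\le\max\nu\ll X^{-\sigma}$, Cauchy--Schwarz gives
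\[
 \Bigl|\sum_{\mathbf k}\nu(\mathbf k)\sum_u\Delta_{k_1}\cdots\Delta_{k_\sigma}G(u)\Bigr|
 \ll X^{-\sigma/2}\norm G_{U^{\sigma+1}}^{2^\sigma}
 \ll X\norm{g_1}_{U^{\sigma+1}(X)}^{2^\sigma}.
\]
There are $O(X^{E-1})$ relevant values of $\y'$. Thus \eqref{eq:box} yields $\delta^A\ll\norm{g_1}_{U^{\sigma+1}(X)}^{2^\sigma}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gowers}]
We estimate the quantity $U$ in Proposition~\ref{prop:transfer}. Translating the $f_i$ and enlarging $C$, we may assume that the maximum occurs at $\mathbf c=0$. This does not change the norms of $f_1$. Write $g_\x=g_{\x,0}$.

Let $F_i$ be the part of $P_i$ of degree $d$. For $i\in I\setminus\{1\}$, the form $F_i/a_i-F_1/a_1$ is nonzero by hypothesis. Choose $\vv\in\Z^n$ at which none of these forms vanishes, with all coordinates divisible by $\prod_{i\in I}a_i$. Then
\[
 P_i(\x+z\vv)=P_i(\x)+a_ip_{i,\x}(z)\qquad(i\in I),
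\]
where $p_{i,\x}\in\Z[z]$ has no constant term. Its coefficient of $z^d$ is $b_i=F_i(\vv)/a_i$, and $b_i\ne b_1$ for $i\ne1$. For $|\x|\ll N$ and $z\in[N]$, we have $p_{i,\x}(z)\ll X$.

By H\"older's inequality and positivity, there is a constant $C_3$ such that
\[
 U^4\ll\frac1{N^nX^3}\sum_{|\x|\le C_1N}\norm{g_\x}_{U^2}^4
 \le\frac1{N^{n+1}X^3}\sum_{|\x|\le C_3N}\sum_{z\in[N]}\norm{g_{\x+z\vv}}_{U^2}^4.
\]
Expanding the norm gives
\[
 \norm{g_{\x+z\vv}}_{U^2}^4=\sum_{h,h'}\sum_u\prod_{i\in I}
 (\Delta_{a_ih}\Delta_{a_ih'}f_i)\bigl(P_i(\x)+a_i(u+p_{i,\x}(z))\bigr),
\]
and only $h,h'\ll X$ contribute. For each $\x,h,h'$, apply Lemma~\ref{lem:uniform} to the functions
\[
 g_i(u)=(\Delta_{a_ih}\Delta_{a_ih'}f_i)(P_i(\x)+a_iu).
\]
Using \eqref{eq:G1}, and then H\"older's inequality and \eqref{eq:G2}, we obtain
\[
 U^4\ll X^{-2}\sum_{h,h'\ll X}\bigl(\norm{\Delta_{a_1h}\Delta_{a_1h'}f_1}_{U^s(X)}+N^{-1}\bigr)^c
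 \ll\norm{f_1}_{U^{s+2}(X)}^{4c}+N^{-c}.
\]
Put $\varepsilon=\norm{f_1}_{U^{s+2}(X)}+N^{-1}\ll1$. Then $U\ll\varepsilon^{c/4}$. Proposition~\ref{prop:transfer} with $\delta=\min(1,\varepsilon^{c/6})$ bounds the left side of \eqref{eq:gowers} by $O(L^2\varepsilon^{c/12})$. Renaming $s$ and $c$ completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

For a prime $p$ and a squarefree integer $q$, put
\[
 \gamma_p(t)=\frac p{p-1}1_{p\nmid t}-1,\qquad \gamma_q=\prod_{p\mid q}\gamma_p.
\]
Thus $\gamma_p(t)$ equals $-1$ if $p\mid t$ and $1/(p-1)$ otherwise. In particular, $\gamma_q$ has period $q$ and $|\gamma_q|\le1$. We use Heath-Brown's model \cite{HB85} for the primes,
\[
 \Lambda_Q(t)=\sum_{q\le Q}\mu^2(q)\gamma_q(t).
\]
The following estimate is proved in Appendix~\ref{app}.

\begin{proposition}\label{prop:model}
Fix $s\ge2$ and $B>0$. For $2\le Q\le(\log X)^B$,
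\[
 \norm{(\vartheta-\Lambda_Q)1_{[-X,X]}}_{U^s(X)}\ll_{s,B}Q^{-1/2^{s+1}}.
\]
\end{proposition}

Let $\tau_Q(t)$ be the number of squarefree $k\le Q$ dividing $t$. Since $|\gamma_q(t)|=1/\varphi(q/(q,t))$,
\begin{equation}\label{eq:majorant}
 |\Lambda_Q(t)|\ll\tau_Q(t)\log Q.
\end{equation}

\begin{lemma}\label{lem:moments}
Fix a nonzero $P\in\Z[x_1,\dots,x_n]$ and positive integers $j,A,B$. For $2\le Q\le(\log N)^B$ and $Y\ge N$,
\[
 \sum_{\substack{|\x|\le Y\\\tau_Q(P(\x))>\log N}}\tau_Q(P(\x))^j\ll Y^n(\log N)^{-A}.
\]
\end{lemma}

\begin{proof}
Put $i=j+A+1$. For squarefree $k\le Q^i\le Y$, the number of $|\x|\le Y$ with $k\mid P(\x)$ is $\ll Y^n\prod_{p\mid k}(C_P/p)$, for a constant $C_P$. Expanding the $i$th power gives
\[
 \sum_{|\x|\le Y}\tau_Q(P(\x))^i\ll Y^n\prod_{p\le Q}\Bigl(1+\frac{2^iC_P}p\Bigr)
 \ll Y^n(\log\log N)^{O(1)}\ll Y^n\log N.
\]
The sum in the lemma is at most $(\log N)^{-A-1}$ times this one.
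\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Order the polynomials so that their degrees satisfy $d_1\ge\dots\ge d_R$. Put $Q_i=(\log N)^{B_i}$, where the integers $4A\le B_1\le\dots\le B_R$ will be chosen successively.

\medskip
\noindent\textit{Replacing the primes by the model.}
By telescoping,
\[
 \sum_{\x\in N\RR}\Bigl(\prod_{i=1}^R\vartheta(P_i(\x))-\prod_{i=1}^R\Lambda_{Q_i}(P_i(\x))\Bigr)=\sum_{j=1}^RE_j,
\]
where
\[
 E_j=\sum_{\x\in N\RR}\ \prod_{i<j}\Lambda_{Q_i}(P_i(\x))\cdot(\vartheta-\Lambda_{Q_j})(P_j(\x))\cdot\prod_{i>j}\vartheta(P_i(\x)).
\]
The function $\gamma_q(P_i(\x))$ is a combination of $q^n$ linear phases, with coefficients of modulus at most $1$. Hence
\begin{equation}\label{eq:Ej}
 |E_j|\le(Q_1\cdots Q_{j-1})^{n+1}\sup_{\bxi}
 \Bigl|\sum_{\x\in N\RR}e(\bxi\cdot\x)f(P_j(\x))\prod_{i>j}\vartheta(P_i(\x))\Bigr|.
\end{equation}
Here $f=(\vartheta-\Lambda_{Q_j})1_{[-X,X]}$, and $X=CN^{d_j}$ is chosen so that $|P_i|\le X$ on $N\RR$ for $i\ge j$.

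Write $f=f'+f''$, where $f''$ is the restriction of $f$ to the set $\tau_{Q_j}>\log N$. By \eqref{eq:majorant},
\[
 |f'|\ll(\log N)^2,\qquad |f''|\ll\tau_{Q_j}\log N.
\]
Lemma~\ref{lem:moments} shows that $f''$ contributes $O(N^n/Q_j)$ to the sum in \eqref{eq:Ej}. The same lemma for the polynomial $P(t)=t$, together with \eqref{eq:G3}, gives $\norm{f''}_{U^s(X)}\ll1/Q_j$ for every fixed $s$. Proposition~\ref{prop:model} then gives $\norm{f'}_{U^s(X)}\ll Q_j^{-1/2^{s+1}}$.

Theorem~\ref{thm:gowers} applies to $P_j,\dots,P_R$ with degree $d_j$. We use the functions $f'$ and $\vartheta1_{[-X,X]}$, divided by suitable multiples of $(\log N)^2$ and $\log N$. This gives
\[
 E_j\ll N^n(Q_1\cdots Q_{j-1})^{n+1}(\log N)^{2n+R+1}Q_j^{-c_j},
\]
where $c_j>0$ does not depend on $B_1,\dots,B_R$. Taking $B_j$ large in terms of $A,B_1,\dots,B_{j-1}$, we obtain $E_j\ll N^n(\log N)^{-A}$.

\medskip
\noindent\textit{The main term.}
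For $J\subseteq[R]$ and a tuple $\mathbf q=(q_1,\dots,q_R)$ of squarefree integers, put
\[
 M_p(J)=p^{-n}\sum_{\x\in\F_p^n}\prod_{i\in J}\gamma_p(P_i(\x)),\qquad
 M(\mathbf q)=\prod_pM_p(\{i:p\mid q_i\}).
\]
Then $M_p(\varnothing)=1$ and $\sum_JM_p(J)=\beta_p$. Splitting into residue classes and using the Chinese remainder theorem, we find that
\begin{equation}\label{eq:modelsum}
 \sum_{\x\in N\RR}\prod_{i=1}^R\Lambda_{Q_i}(P_i(\x))
 =\vol(\RR)N^n\sum_{q_i\le Q_i}M(\mathbf q)+O\bigl(N^{n-1}(Q_1\cdots Q_R)^2\bigr).
\end{equation}

A form that is reducible over $\C$ has Birch rank at most $2$. Since $K(d,D)\ge3$, each $P_i$ is absolutely irreducible. By the Lang--Weil estimate it has $p^{n-1}+O(p^{n-3/2})$ zeros in $\F_p^n$. Hence $M_p(\{i\})\ll p^{-3/2}$. For $i\ne j$, the polynomials $P_i,P_j$ are coprime, so they have $O(p^{n-2})$ common zeros. Using $|\gamma_p(t)|\le\min\{1,\,1_{p\mid t}+1/(p-1)\}$, we get $M_p(J)\ll p^{-2}$ for $|J|\ge2$. Therefore
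\[
 \sum_{\mathbf q}|M(\mathbf q)|\operatorname{lcm}(q_1,\dots,q_R)^{1/4}
 =\prod_p\bigl(1+O(p^{-5/4})\bigr)<\infty.
\]
It follows that the sum over $\mathbf q$ in \eqref{eq:modelsum} equals $\Sing+O(Q_1^{-1/4})$. This proves \eqref{eq:main}.

Finally, $\beta_p=1+O(p^{-3/2})$. Thus $\Sing$ converges absolutely, and it vanishes exactly when some $\beta_p$ does, that is, when $P_1\cdots P_R$ has a fixed prime divisor.
\end{proof}

\section{Proof of Theorem~\ref{thm:hasse}}\label{sec:hasse}

Let $S$ be a finite set of primes containing those that ramify in some $k_i$ and the fixed prime divisors of $F_1\cdots F_R$. For $v\in S\cup\{\infty\}$, let $\x_v$ be the $\x$-component of a solution of \eqref{eq:norm} over $\Q_v$. Put $k=\prod_i[k_i:\Q]$. Every nonzero $k$th power is a norm from each $k_i$. After multiplying by such a power, we may assume that $\x_p\in\Z_p^n$ for $p\in S$. Let $c_i$ be the integer with the sign of $F_i(\x_\infty)$ and with
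\[
 |c_i|=\prod_{p\in S}p^{v_p(F_i(\x_p))}.
\]

The local norm groups are open. Hence there are $\mathbf a\in\Z^n$ and a positive multiple $M$ of $c_1\cdots c_R$, composed of primes in $S$, with the following property. Whenever $\x\equiv\mathbf a\pmod M$ and $p\in S$, the value $F_i(\x)$ is a local norm from $k_i$ at $p$ and has the same $p$-adic valuation as $c_i$. Put
\[
 P_i(\y)=c_i^{-1}F_i(\mathbf a+M\y)\in\Z[\y].
\]
These polynomials satisfy the hypotheses of Theorem~\ref{thm:main}. Their values are prime to every $p\in S$. For $p\notin S$, the map $\y\mapsto\mathbf a+M\y$ permutes $\F_p^n$. Thus $P_1\cdots P_R$ has no fixed prime divisor.

Let $\RR$ be a box around $\x_\infty$ on which every $F_i/c_i$ is positive. For large $N$, Theorem~\ref{thm:main} gives $\y\in N\RR\cap\Z^n$ such that each $p_i=P_i(\y)$ is a positive prime. Put $\x=\mathbf a+M\y$. Then $F_i(\x)=c_ip_i$ is a local norm from $k_i$ at $\infty$ and at the primes in $S$. At any other prime $p\ne p_i$ it is a unit and $k_i$ is unramified, so it is again a local norm. The reciprocity law shows that it is also a local norm at $p_i$. By Hasse's norm theorem for cyclic extensions, it is a norm from $k_i$. \qed

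\appendix
\section{Appendix. Gowers norms and the periodic model}\label{app}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
We may assume that $X$ is a large integer. Both functions are even, and the point $t=0$ has a negligible effect. It is therefore enough to work on $[X]$. By \eqref{eq:G3}, we may also replace $\vartheta$ by the von Mangoldt function $\Lambda$.

Put $z=\exp((\log X)^{1/10})$ and $P(z)=\prod_{p<z}p$, and let
\[
 \Lambda^\flat=\prod_{p<z}(1+\gamma_p)=\sum_{q\mid P(z)}\gamma_q
\]
be the Cram\'er model. For every $A>0$,
\begin{equation}\label{eq:leng}
 \norm{(\Lambda-\Lambda^\flat)1_{[X]}}_{U^s(X)}\ll_{s,A}(\log X)^{-A}.
\end{equation}
Indeed, Leng \cite[Theorem 6]{Leng} proves this with $\Lambda^\flat$ replaced by the Siegel model, which includes a term for a possible exceptional character of conductor $q_*$; see also \cite[Proposition 4.6]{MTW}. By \cite[Theorem 2.5]{TT}, the two models differ by $O(q_*^{-c})$ in this norm, for some $c=c(s)>0$. Siegel's theorem gives $q_*\gg_{A'}(\log X)^{A'}$ for every $A'$.

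Since $Q<z$, it remains to estimate
\[
 \Lambda^\flat-\Lambda_Q=\sum_{q\mid P(z),\ q>Q}\gamma_q.
\]
Put $Y=X^{1/2^{s+3}}$ and $\eta=1/\log z$. For $p<z$ we have $p^\eta<3$. Hence, for $t\in[X]$,
\[
 \sum_{q\mid P(z),\ q>Y}|\gamma_q(t)|
 \le Y^{-\eta}\prod_{p<z}\bigl(1+3|\gamma_p(t)|\bigr)
 \ll\exp\bigl(-2^{-s-3}(\log X)^{9/10}\bigr)\tau(t)^2\log X,
\]
where $\tau$ is the divisor function. By \eqref{eq:G3} and the standard moment bounds for $\tau$, this part has norm $O((\log X)^{-A})$ for every $A$.

Let $g$ be the sum of $\gamma_q1_{[X]}$ over $q\mid P(z)$ with $Q<q\le Y$. Then
\[
 \norm g_{U^s}^{2^s}=\sum_{(q_\omega)}\ \sum_{(t,\mathbf h)\in\mathcal K}\ \prod_{\omega\in\{0,1\}^s}\gamma_{q_\omega}(t+\omega\cdot\mathbf h),
\]
where $\mathcal K\subseteq[-X,X]^{s+1}$ is the convex set on which all $t+\omega\cdot\mathbf h$ lie in $[1,X]$. Let $k\le Y^{2^s}$ be the least common multiple of the $q_\omega$. The inner sum is $\vol(\mathcal K)$ times the mean of the product modulo $k$, with error $O(kX^s)$. These errors total $O(Y^{2^{s+1}}X^s)=O(X^{s+1/4})$.

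The mean factors over the primes dividing $k$. The factor at $p$ is zero if $p$ divides exactly one $q_\omega$, because $\gamma_p$ has mean zero. Otherwise it has modulus at most $4/p^2$. This is because two different forms $t+\omega\cdot\mathbf h$ are independent modulo $p$, and $|\gamma_p|\le1$ has mean $2/p$. A given squarefree $k>Q$ arises from at most $\tau(k)^{2^s}$ tuples. Consequently
\[
 \norm g_{U^s(X)}^{2^s}\ll\sum_{k>Q}\frac{\tau(k)^{2^s+2}}{k^2}+X^{-3/4}\ll Q^{-1/2}.
\]
Together with \eqref{eq:leng} for $A=B$, this proves the proposition.
\end{proof}

\end{document}
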